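\documentclass{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}

\title{Strictly Local Fault-Tolerant Error Correction\\ for Arbitrary Non-Abelian Anyons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Existing threshold theorems for non-abelian anyons rely on a noiseless classical decoder, and they guarantee a lifetime that is at best a stretched exponential of the system size. We present a correction procedure that needs no reliable component. It is a fixed two-dimensional circuit of local gates, with a bounded number of noisy control bits per site, and it moves anyons at finite speed. We prove that it has a threshold against general local noise, which may be coherent and non-Markovian. Below the threshold, the error after $T$ steps on an $L\times L$ torus is at most $T\exp(-L/\mathrm{polylog}\,L)$, which is optimal up to the polylogarithm. The theorem holds for every modular anyon model in the usual phenomenological description, including Fibonacci anyons, and microscopically for every Levin--Wen model.
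\end{abstract}

\section{Introduction}

A two-dimensional system with anyonic excitations can store quantum information in its ground space, where no local operator can read or alter it \cite{Kitaev}. Noise nevertheless creates anyons at a constant density, and they corrupt the information once they wander far enough. They must therefore be removed by a device that is itself imperfect. For abelian anyons it has long been known that this is possible below a threshold error rate \cite{Dennis}.

The first such result for non-abelian anyons is due to Dauphinais and Poulin \cite{DP}, who adapted the hierarchical automata of G\'acs \cite{Gacs} and Harrington \cite{Harrington}. Their argument covers non-cyclic models, a class that excludes Fibonacci anyons. It assumes reliable classical processing and instantaneous transport of anyons, and it bounds the failure probability by $\exp(-\Omega(L^\gamma))$ for a small $\gamma$. Numerical evidence for Fibonacci anyons followed \cite{Schotte}, as did proofs for the quantum doubles of $D_4$ \cite{Davydova} and $S_3$ \cite{Lyons}. The strongest result to date is that of Ren, Davydova, Balasubramanian and Bauer \cite{Ren}. They prove a circuit-level threshold for all non-chiral phases, with anyons moving at finite speed. Their noise is local stochastic, their decoder is a fast, non-local and noiseless classical computer, and their lifetime is quasi-stretched-exponential.

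Local correction has been developed mostly for stabilizer codes. Balasubramanian, Davydova and Lake \cite{BDL} protect the toric code with a hard-wired, noisy local circuit modelled on Tsirelson's automaton \cite{Tsirelson}. Selub, Bhardwaj and Lake \cite{Selub} treat all translation-invariant topological stabilizer codes, using noiseless local processors. To our knowledge, the lifetimes proved for local decoders of two-dimensional topological codes all have the form $\exp(L^\gamma)$ with $\gamma<1$. Other autonomous memories are constructed in \cite{Dunnweber,Drechsler}, and local stabilization of non-abelian order against heralded noise is studied in \cite{Chirame}.

Here we prove a threshold theorem (Theorem~\ref{thm}) that strengthens the memory thresholds of both \cite{DP} and \cite{Ren} in three ways.
\begin{enumerate}[nosep]
\item The whole procedure is a geometrically local circuit with bounded resources per site. The classical control is as noisy as everything else.
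\item The noise may be coherent and may have memory.
\item The lifetime is $\exp(L/\mathrm{polylog}\,L)$. For a local decoder this appears to be new even for the toric code.
\end{enumerate}
The theorem applies to all modular anyon models, cyclic or not, in the description used in \cite{DP}, and to lattice models of all the phases treated in \cite{Ren}.

Our procedure never identifies a topological charge. It asks only whether a site is occupied, and it moves whatever is there, so the fusion rules play no role. It has two parts. The first is a self-simulation in the style of \cite{Tsirelson,Gacs,BDL}, which reduces the noise to $1/\mathrm{poly}(L)$ at a polylogarithmic length scale. As in \cite{Ren}, each decision moves an anyon by only one site, which limits the harm done by a wrong decision. The second part runs on top of the simulation and tolerates a number of faults linear in its size. It grows non-neutral clusters, as clustering and union-find decoders do \cite{BH,WH,DN}, but with noisy local rules. The main obstacle is that errors of different scales can become entangled by braiding \cite{DP}. We handle this with a combinatorial form of charge conservation that survives coarse-graining.

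Section~\ref{sec:sys} lists the properties of anyons that we use. Section~\ref{sec:noise} describes and classifies the noise, and Section~\ref{sec:proc} gives the procedure. Section~\ref{sec:hist} reduces its analysis to a classical problem, which is solved in Section~\ref{sec:thr}. Section~\ref{sec:disc} discusses limitations. The appendix treats Levin--Wen models.

\section{Basic Properties of Anyonic Systems}\label{sec:sys}

Distances in space and in space-time are measured in the maximum norm. A rectangle on a torus has sides of at most half the circumference. For a set $B$ of sites, $B^{+j}$ consists of the sites within distance $j$ of $B$, and $B^{-j}$ of those at distance more than $j$ from its complement.

We consider a finite-dimensional system on an $L\times L$ torus. Each rectangle has an algebra of operators supported in it, and the algebras of disjoint rectangles commute. There are commuting projectors $\Pi_x$ supported in $x^{+1}$, and we write $\Pi_B=\prod_{x\in B}\Pi_x$. A site is \emph{empty} if $\Pi_x=1$. Otherwise it is \emph{occupied}, or holds a \emph{defect}. The code space is the space in which all sites are empty.

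\begin{definition}
A family of such systems is \emph{anyonic} if the following hold for some $r\ge1$ independent of $L$.
\begin{enumerate}[label=(A\arabic*),nosep]
\item \emph{Indistinguishability.} If $B$ is a rectangle and $E$ is supported in $B^{-r}$, then $\Pi_BE\Pi_B\in\mathbb C\,\Pi_B$.
\item \emph{Mobility.} For nearest neighbours $u,v$ there is a channel $\mathcal M_{uv}$ supported in $u^{+r}$. Its Kraus operators are $\Pi_u$ and operators $M=\Pi_uM(1-\Pi_u)$ with $(1-\Pi_y)M\Pi_y=0$ for all $y\ne v$.
\item \emph{Annihilation.} For each $u$ there is a channel $\mathcal A_u$ supported in $u^{+r}$. Its Kraus operators are $\Pi_u$ and operators $M=M(1-\Pi_u)$ with $(1-\Pi_y)M\Pi_y=0$ for all $y$. Whenever $B$ is a rectangle and $B^{-r}$ contains $u$ and the support of $E$, they satisfy
\[(1-\Pi_u)\,M\,\Pi_{B\setminus u}E\,\Pi_B=0 .\]
\end{enumerate}
\end{definition}

Thus $\mathcal M_{uv}$ empties $u$ and can create a defect only at $v$. The channel $\mathcal A_u$ removes a defect that is the sole remnant of a local operation on the vacuum.

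\begin{proposition}\label{prop}
The following systems are anyonic: (a) any unitary modular anyon model, described by a charge at each site together with the fusion space of these charges on the torus; (b) the Levin--Wen model of any unitary fusion category.
\end{proposition}

\begin{proof}
In (a), the operators supported in a rectangle are the anyon diagrams drawn in it, and $\Pi_x$ projects on the trivial charge at $x$. A closed diagram in a disc is a scalar, which gives (A1). For (A2), let $M$ run over the normalized fusion vertices that merge a non-trivial charge at $u$ with the charge at $v$ and leave the result at $v$. For (A3), take $M=1-\Pi_u$ and note that no diagram creates a single non-trivial charge from the vacuum. Part (b) is proved in the appendix.
\end{proof}

\section{Errors}\label{sec:noise}

\subsection{The noise model}

Our circuit is a sequence of \emph{steps}. Each step is a bounded-depth circuit of local channels acting on the system and on a bounded number of bits per site. Let $\rho\ge r$ bound both the diameter of a gate and the distance over which one step can carry an influence. Every gate, including idling and classical logic, is a \emph{location}.

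We use the local noise model of Aliferis, Gottesman and Preskill \cite{AGP}. Dilate all gates to isometries, with their discarded outputs placed in an environment. The noisy evolution is an isometry $V=\sum_{\mathcal F}V_{\mathcal F}$, where $\mathcal F$ runs over sets of locations. Each $V_{\mathcal F}$ is a linear combination of products in which the locations outside $\mathcal F$ are ideal, those in $\mathcal F$ are replaced by arbitrary operators on their supports, and the environment evolves arbitrarily. The noise has \emph{strength} $\eta$ if
\begin{equation}\label{eq:noise}
\Big\|\sum_{\mathcal F\supseteq I}V_{\mathcal F}\Big\|\le\eta^{|I|}\qquad\text{for every set $I$ of locations.}
\end{equation}
This covers systematic unitary errors and weak local coupling to a non-Markovian bath. Local stochastic noise of rate $p$, such as thermal pair creation with measurement errors, has strength $\sqrt p$ after purification.

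\subsection{Noise classification}

We use constants $R,\Delta,Q,U$, fixed in Section~\ref{sec:proc}, with $\Delta\ge\max(2R+2,4\rho)$ and $Q,U>\Delta$. Given $\mathcal F$, let $F_0$ be the set of points $(x,t)$ such that step $t$ has a faulty location within distance $\rho$ of $x$.

Divide space-time into \emph{cells} of size $Q\times Q\times U$, and regard the cells as the points of a coarser lattice. For a set $F$ of points, let $F'$ be the set of cells $z$ such that the part of $F$ lying in cells within distance $R$ of $z$ has diameter greater than $\Delta$. The faults of higher levels are defined by $F_{k+1}=F_k'$.

\subsection{The renormalized noise strength}

For a function $g$ of the fault set, write $\langle g\rangle=\sum_{\mathcal F}g(\mathcal F)V_{\mathcal F}$. Let $\chi^k_I$ be the indicator of the event $I\subseteq F_k$.

\begin{lemma}\label{lem:noise}
There is a constant $\eta_c>0$ such that, for $\eta\le\eta_c$ and all $k$ and $I$,
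\[\|\langle\chi^k_I\rangle\|\le\theta_k^{|I|},\qquad\theta_k=2^{-2^k/(2\Delta+1)^3}.\]
\end{lemma}

\begin{proof}
Let $\nu(I)$ be the largest number of points of $I$ that are pairwise more than $\Delta$ apart. Then $|I|\le(2\Delta+1)^3\nu(I)$. We show that $\|\langle\chi^k_I\rangle\|\le\eta_k^{\nu(I)}$, where $\eta_0=C_0\eta$ and $\eta_{k+1}=C_0\eta_k^2$ for a constant $C_0$.

The indicator $\chi^{k+1}_I$ is a Boolean function $g$ of the indicators of $j=O(\nu(I))$ points of level $k$. M\"obius inversion gives
\[\chi^{k+1}_I=\sum_S\alpha_S\,\chi^k_S,\qquad \alpha_S=\sum_{S'\subseteq S}(-1)^{|S\setminus S'|}g(S'),\qquad\sum_S|\alpha_S|\le3^j .\]
If $\alpha_S\ne0$, then $S$ contains two points more than $\Delta$ apart in the $R$-neighbourhood of each cell of $I$. Cells that are more than $\Delta$ apart have neighbourhoods more than $\Delta$ apart, so $\nu(S)\ge2\nu(I)$. This proves the inductive step as long as $\eta_k\le1$.

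The same expansion and \eqref{eq:noise} give the case $k=0$, because $I\subseteq F_0$ requires $\nu(I)$ distinct faulty locations. With $\eta_c=1/(2C_0^2)$ we obtain $\eta_k=(C_0^2\eta)^{2^k}/C_0\le2^{-2^k}$.
\end{proof}

\section{The Error-Correction Procedure}\label{sec:proc}

\subsection{Programs}

Each site carries two bits $a$ and $b$, initially zero. A \emph{program} specifies the following for each time $t\in\mathbb Z$.
\begin{itemize}[nosep]
\item For each site $x$, a rule that computes its new bits from the bits in $x^{+1}$ and the occupation of $x$. The rule must map the all-zero input to zero.
\item A set of \emph{arrows} $u\to v$ between nearest neighbours, any two of them at distance at least $2$. An arrow \emph{fires} if $b(u)=1$ at the start of the step.
\end{itemize}
One physical step copies the occupations to temporary bits, updates $a$ and $b$, applies every $\mathcal A_x$, and then applies $\mathcal M_{uv}$ for each arrow that fires. Overlapping gates are arranged in a bounded number of layers. Each gate can be realized by a local unitary and the reset of ancillas, so nothing is reported to an outside observer.

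The constants are chosen in the following order:
\[R=10^6,\quad w=\max(500,10\rho),\quad\Delta=\max(2R+2,4\rho),\quad\delta=\Delta+8,\quad\mu=2^{16}\delta+w .\]
Next, $Q=2h+1\ge8\mu$ is an odd integer large enough to accommodate the Boolean circuits of bounded size used below. Finally, $U$ is the length of the schedule that we now describe.

\subsection{Simulation by colonies}

Let $\mathsf P$ be a program on a torus whose side is a multiple of $6$ and at least $10R$. We define a program $\mathcal S(\mathsf P)$ on a torus $Q$ times larger. Site $x$ is represented by a $Q\times Q$ \emph{colony} $B_x$ with centre $c_x$, and step $\tau$ by a \emph{working period} of $U$ steps.

Each colony has $35$ \emph{memory sites}, and all memory sites on the torus are more than $\Delta$ apart. Their $a$ bits hold seven copies each of five bits: an occupation bit $d$, the two current bits of $x$, and its two next bits. The current and next bits exchange roles after each period.

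A period is divided into \emph{rounds} of a common length greater than $\Delta+2w$. A round acts independently in disjoint \emph{workspaces}. In each, it clears the $b$ bits and uses them to evaluate a Boolean function of memory bits and occupations. It then either writes the result to one memory site or uses it to control arrows. No other $a$ bit is changed. All our functions vanish on the zero input, so they can be built from nearest-neighbour copies, swaps, ANDs and XORs, which are admissible rules.

\paragraph{Collections.} A \emph{collection} is specified by rectangles $K\subseteq A$, a target $c\in K$, an enabling bit $e$ and a flow $\varphi$. It lasts $3Q$ rounds. Each round evaluates $e$ afresh and polls $K\setminus\{c\}$. If $e=1$ and a defect is found, the round \emph{fires} and sets $b=1$ throughout $A$. Otherwise it sets $b=0$. It then runs through a list of arrows, one per step, that carries each $p\in A$ to $\varphi(p)$.

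In coordinates centred at $c$, we use two flows, both fixing the origin:
\[\varphi_\square(p)_i=\sgn(p_i)\min(|p_i|,\|p\|-1),\qquad\varphi_\times(p)_i=p_i-\sgn(p_i).\]
For $\varphi_\square$, the list treats the square rings around $c$ from the inside out. In each ring it moves the corners to adjacent sites of the ring, and then moves the other sites inwards. For $\varphi_\times$, it makes a horizontal pass in order of increasing $|p_1|$ and then a vertical pass in order of increasing $|p_2|$. Whatever the values of the $b$ bits, a round displaces a defect by at most $1$.

Both flows move each coordinate monotonically towards $c$, and neither increases distances. For $\varphi_\square$ the latter holds because $\varphi_\square(p)_i$ is the median of $p_i$ and $\pm\max(\|p\|-1,0)$.

\paragraph{Sweeps.} Colour the colonies with four colours in a $2\times2$ pattern. A \emph{sweep} treats the colours in turn. For each colony of the current colour it runs the collection with $K=B_x$, $A=B_x^{+\mu}$, $c=c_x$, $e=1$ and flow $\varphi_\square$, in the workspace $A$.

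\paragraph{The working period.} Period $\tau$ has four phases.
\begin{enumerate}
\item \emph{Reading.} For $j=1,\dots,7$, perform three sweeps and then a reading round. That round waits $w$ steps, samples the occupation of $c_x$, and writes it to the $j$th copy of $d$.
\item \emph{Voting.} For $d$ and for each current bit, hold three votes in succession. A vote has seven rounds, the $j$th of which replaces copy $j$ by the majority of the seven copies.
\item \emph{Transport.} For each arrow $u\to v$ in step $\tau$ of $\mathsf P$, run two collections with target $c_v$ and flow $\varphi_\times$, in the workspace $(B_u\cup B_v)^{+\mu}$. Their bit $e$ is the product of the majority values of $d$ and $b$ in colony $u$. In the first, $K=A$ is the segment from $c_u$ to $c_v$. In the second, $K=B_u\cup B_v$ and $A=K^{+\mu}$.
\item \emph{Update.} Compute each copy of each next bit in a round of its own, by applying the rule of $\mathsf P$ to the majority values in the surrounding $3\times3$ colonies. Nine colours keep the workspaces disjoint.
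\end{enumerate}
Simultaneous collections have workspaces more than $Q/2$ apart, so $\mathcal S(\mathsf P)$ is a program.

\subsection{The top-level program}

On an $n\times n$ torus, put $m=\lfloor n/(1000w)\rfloor$ and call a site \emph{flagged} if $a=1$. A \emph{cycle} has four parts.
\begin{enumerate}[label=(\roman*),nosep]
\item Flag every occupied site.
\item For $n^2$ steps, flag every site that has both a flagged horizontal neighbour and a flagged vertical neighbour.
\item Run through all westward arrows, column by column from east to west, going twice around the torus. Do the same southwards. Each arrow $u\to v$ has a step of its own, preceded by a step that sets $b(u)=a(u)a(v)$. Then wait $w$ steps.
\item Set $b$ equal to the occupation. For $n^2$ steps, spread the value $b=1$ to flagged sites at distance $1$. For $w$ more steps, spread it to all sites at distance $1$, flagging the sites that it reaches.
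\end{enumerate}
Without faults, a cycle completes the flags to non-adjacent rectangles and pushes the defects of each rectangle into its south-west corner. It then enlarges by $w$ each rectangle in which a defect survives.

A \emph{check} first sets $b=0$. Then, for $mn$ steps, it sets $b(x)=1$ whenever $x$ is occupied or $b=1$ somewhere in $x^{+1}$. Finally it erases the flag wherever $b=0$. An \emph{epoch} is $22m+1$ cycles followed by a check. The program $\mathsf P_n$ repeats epochs forever. We group the epochs into consecutive \emph{windows} of $m$ epochs, each lasting $O(n^4)$ steps.

The complete procedure is $\mathcal S^\ell(\mathsf P_n)$, on a torus of side $L=nQ^\ell$, with $\ell=O(\log\log n)$.

\section{Histories and Charge Conservation}\label{sec:hist}

We now isolate what the analysis needs from quantum mechanics. Let $D_t$ be the set of sites occupied at the start of step $t$, and let $F$ be a finite set of faulty points. The \emph{activity} is
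\[X=F\cup\{(x,t):x\in D_t\}.\]
A \emph{box} is a set $Z=B\times[t_0,t_1]$, with $B$ a rectangle and $t_1-t_0\ge2w$. Its \emph{shell} consists of its points within distance $w$ of its complement.

\begin{definition}
Let $Y\subseteq X$. A box is \emph{closed} for $Y$ if its shell does not meet $Y$. It is a \emph{stub} for $Y$ if its shell meets $Y$ exactly in a column $\{u\}\times(t_1-w,t_1]$, where $u\in B^{-w}$ and the column is disjoint from $F$. A \emph{reduct} of $X$ is obtained from $X$ by finitely many operations $Y\mapsto Y\setminus Z$, each with $Z$ closed for the current $Y$.
\end{definition}

A stub depicts a lone defect that has emerged from the vacuum and persists. The shell of a large box is almost always crossed by small errors, so it is important to forbid stubs even after those errors have been deleted.

\begin{definition}
A \emph{history} of a program consists of $F$, the sets $D_t$ and the values of the bits, all trivial at early times, subject to three conditions.
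\begin{enumerate}[label=(H\arabic*),nosep]
\item If $(x,t)\notin F$, the bits of $x$ are updated according to the rule.
\item If $(x,t)\notin F$ and $x\in D_{t+1}$, then either $x\in D_t$ and no arrow fires from $x$, or an arrow $u\to x$ fires with $u\in D_t$.
\item No reduct of $X$ has a stub.
\end{enumerate}
The history is \emph{harmless} if the empty set is a reduct of $X$.
\end{definition}

Let the noisy circuit be continued without noise, and expand $V_{\mathcal F}$ into \emph{branches}. A branch fixes a product term for the faults, a Kraus operator for each ideal gate, and the values of all bits. It also fixes $D_t$, by inserting $\Pi_x$ or $1-\Pi_x$ at every site at the start of each step. It acts on the system by an ordered product $W$ of local operators, and it leaves the environment in a vector that does not depend on the encoded state. We discard branches that vanish on the code space at some finite time. A non-vanishing finite branch always has a non-vanishing continuation, because ideal steps are isometries.

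\begin{lemma}\label{lem:branch}
Every remaining branch is a history with $F=F_0$. If it is harmless, then $W$ acts on the code space as a scalar once the activity has ended.
\end{lemma}

\begin{proof}
Conditions (H1) and (H2) follow from the definition of $F_0$ and from the form of the Kraus operators in (A2) and (A3).

Every factor of $W$ is either a projector $\Pi_x$ or is \emph{anchored} at a point $(x,t)\in X$, meaning that it occurs in step $t$ and is supported in $x^{+\rho}$. Indeed, a fault can be anchored at any site of its support, and an ideal gate can find $x$ occupied only if $(x,t)\in X$. Moreover, step $t$ begins with $\Pi_x$ for all $x$ with $(x,t)\notin X$. Call any product with these two properties a \emph{word} for $X$.

Take a word for $Y$ and a box $Z=B\times[t_0,t_1]$ closed for $Y$. Put $\tilde B=B^{-\lfloor w/2\rfloor}$. During $[t_0,t_1]$, every anchor lies in $B^{-w}$ or outside $B$. Among the factors of this interval, call \emph{inner} those anchored in $B^{-w}$ and the $\Pi_x$ with $x\in\tilde B$. Since $w\ge10\rho$, the inner factors commute with the other factors of the interval. Their product begins and ends with $\Pi_{\tilde B}$, which absorbs every inner $\Pi_x$ that overlaps no anchored factor. The product therefore equals $\Pi_{\tilde B}E\Pi_{\tilde B}$ with $E$ supported in $\tilde B^{-r}$, and by (A1) it is a multiple of $\Pi_{\tilde B}$. So a word for $Y$ is a multiple of a word for $Y\setminus Z$.

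It follows that, for any reduct $Y$, the product $W$ is a multiple of a word for $Y$, and this word is non-zero. A word for the empty set is the code projector, which proves the second claim.

Suppose finally that $Z$ is a stub for a reduct $Y$. We separate the inner factors as before. Up to the gate $\mathcal A_u$ in step $t_1-1$, they multiply to an operator of the form $\Pi_{\tilde B\setminus u}E\Pi_{\tilde B}$. That gate is ideal, so by (A3) it leaves $u$ empty. The next anchored inner factor acts through $1-\Pi_u$, and such a factor exists because $u\in D_{t_1}$. The word therefore vanishes. This contradiction proves (H3).
\end{proof}

\section{Threshold for Arbitrary Anyonic Systems}\label{sec:thr}

\subsection{A single burst}

Consider a history of $\mathcal S(\mathsf P)$. Let $d_\tau(x)$, $a_\tau(x)$ and $b_\tau(x)$ be the majority values in colony $x$ at the end of the voting phase of period $\tau$. We first record two facts that hold from any initial configuration.
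\begin{enumerate}[label=(P\arabic*)]
\item If $e=1$ and the last $2Q$ rounds of a collection are fault-free, it ends with $K\setminus\{c\}$ empty. If one of those rounds does not fire, the set is empty and nothing moves again. If they all fire, they carry all of $A$ to $c$.
\item A fault-free sweep leaves defects only at centres, and it leaves none in a colony that had none. Indeed, under $\varphi_\square$ a site outside $K=B_x$ stays in its own colony until it enters $B_x$. A colony can therefore gain defects only through its own collection, to which (P1) applies.
\end{enumerate}

Now fix a cell outside $F'$. The rest of this subsection concerns the cells within distance $200$ of it. A period consists of $282$ stages, each a collection or a single round, and one stage carries an influence across at most three colonies. Faults more than $R$ cells away therefore cannot affect these cells within the periods concerned, and (H3) will be applied only to a box surrounding a single colony. We may thus argue as if $F$ were a single \emph{burst} of diameter at most $\Delta$, starting from an arbitrary configuration two periods before the first period concerned.

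The burst overlaps at most two consecutive rounds, which we call \emph{spoiled}, and it hits at most one memory site. It can therefore falsify at most three copies of any bit. One of the three votes on each bit is unspoiled and makes the seven copies equal. Hence the majorities remain equal to $d_\tau,a_\tau,b_\tau$ throughout the transport and update phases.

Call an arrow $u\to v$ of step $\tau$ \emph{enabled} if $d_\tau(u)=b_\tau(u)=1$. For a set $\Sigma$ of colonies, let $\Gamma_\tau(\Sigma)$ be obtained by removing the sources of the enabled arrows and adding their targets.

The \emph{disturbed interval} runs from the start of the burst until one round after the end of the first sweep that starts after the burst. A reading round outside this interval is \emph{calm}. Since readings are separated by three sweeps, at most one is not calm. A defect is \emph{debris} if it descends from the burst through (H2), and \emph{old} otherwise. The disturbed interval overlaps fewer than $14$ collections, so during it the debris stays within $30$ cells of the burst.

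\begin{lemma}\label{lem:burst}
During a calm reading round, all defects are at centres. Let $\Sigma$ be the set of colonies that such a round finds occupied. Throughout the next calm reading round, the occupied colonies lie in $\Gamma_\tau(\Sigma)$ if the transport phase of period $\tau$ has intervened, and in $\Sigma$ otherwise.
\end{lemma}

\begin{proof}
The first claim follows from (P2). If there is no fault between the two readings, no round of a sweep fires, and each enabled transport carries the defect at $c_u$, if any, to $c_v$. Suppose then that the burst lies between them, and let $t_1$ be the end of the disturbed interval. Let $\Sigma_1$ be $\Gamma_\tau(\Sigma)$ if a transport phase occurs between the first reading and $t_1$, and $\Sigma$ otherwise. At $t_1$ all defects are at centres and no fault follows. It suffices to show that the colonies occupied at $t_1$ lie in $\Sigma_1$.

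\emph{Old defects.} These stay at their centres, with two exceptions. An enabled transport carries the defect at $c_u$ along the segment to $c_v$ within $Q+2$ rounds. In a transport that is not enabled, the spoiled rounds may shift it by at most two sites. This can happen in only one workspace. The shifted defect then makes at most two rounds of the next sweep fire, and they return it to its centre. So all old defects end in $\Sigma_1$. We call these two rounds and the spoiled rounds \emph{exceptional}.

\emph{Size of the debris.} Assume for now that the debris avoids the segment during the first collection of every enabled transport. A non-exceptional round then moves debris only if the debris meets $K$. As long as its diameter is at most $\delta<\mu$, all of it then lies in $A$, and applying $\varphi$ does not increase the diameter. Each exceptional round adds at most $2$. The diameter is therefore at most $\Delta+8=\delta$ at the end of every round.

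If instead the debris meets such a segment, this bound holds until it does. The debris then stays within $2\delta$ of the segment during the first collection, so it lies in $B_u\cup B_v$. At most the first round of the second collection is spoiled. By (P1), all surviving debris ends at $c_v$, and $v\in\Sigma_1$. We may thus keep the assumption.

Suppose that $c_y$ is occupied at $t_1$ with $y\notin\Sigma_1$. Its defect is debris, and we use it to construct a stub.

\emph{No old defect is nearby.} Suppose that $y$ is the source of an enabled transport before $t_1$. The burst must then have begun after the first collection of that transport. Otherwise the second collection would empty $B_y$ by (P1), and $B_y$ would stay empty by (P2). So the old defect of $y$, if any, left long before the burst. If $y$ is not such a source, then $y\notin\Sigma$. In neither case is $y$ the target of an enabled transport. Hence no old defect visits $B_y^{+\mu}$ from $w$ steps before the burst until $t_1$.

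\emph{The debris stays nearby.} Let $q(t)$ be a line of ancestors of the defect at $c_y$, going back to the burst. Let $\lambda(t)$ be its distance from $B_y$. Consider the non-exceptional rounds of one collection, after the burst. Suppose that they move $q$ a total of $j>0$ times and end with $\lambda=\lambda_1<h$. Then $q$ started within $\delta$ of $K$, and there are two cases.
\begin{itemize}[nosep]
\item If $B_y\subseteq K$, then $y$ is the colony being swept or the source of the transport. Each coordinate of $q$ moves monotonically towards $c$, so $\lambda\le\max(\lambda_1,\delta)$ throughout.
\item Otherwise $B_y$ is disjoint from $K$. The point $q$ ends at distance at least $\min(j-\delta,h)$ from the complement of $K$. So $j\le\lambda_1+\delta$, and $\lambda\le2\lambda_1+\delta$ throughout.
\end{itemize}
We work backwards from $\lambda(t_1)=0$, through fewer than $14$ collections and at most four exceptional rounds. This gives $\lambda\le2^{14}(\delta+4)\le2^{15}\delta$. The burst and all its debris therefore lie within $2^{16}\delta=\mu-w$ of $B_y$.

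Nothing moves during the last round before $t_1$, and $c_y$ is then the only occupied site of $B_y^{+\mu}$. The box with base $B_y^{+\mu}$, extending from $w$ steps before the burst to $t_1$, is a stub for $X$. This contradicts (H3).
\end{proof}

\subsection{Renormalization of histories}

\begin{lemma}\label{lem:sim}
Given a history of $\mathcal S(\mathsf P)$, the sets $D'_\tau=\{x:d_\tau(x)=1\}$, the bits $a_\tau,b_\tau$ and the fault set $F'$ form a history of $\mathsf P$. Let $X'$ be its activity. If this history is harmless, so is the original one. Every point of $X$ lies within $100$ cells of $X'$ or of $F$.
\end{lemma}

\begin{proof}
\emph{Local rules.} Work near a cell outside $F'$. The update phase computes the next bits from the correct majorities. At most three copies are falsified before the end of the next voting phase, so (H1) holds.

The bit $d_\tau(x)$ equals the outcome of some calm reading of period $\tau$. This is trivial if the calm readings disagree. If they agree, at most three copies ever take the other value: one through a direct hit, and two through spoiled or non-calm rounds. (If two voting rounds are spoiled, all readings of the period are calm.) Let $\Sigma^{\rm first}_\tau$ and $\Sigma^{\rm last}_\tau$ be the sets found by the first and last calm readings of the period. Lemma~\ref{lem:burst} gives $\Sigma^{\rm last}_\tau\subseteq D'_\tau\subseteq\Sigma^{\rm first}_\tau$, and therefore
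\begin{equation}\label{eq:chain}
D'_{\tau+1}\subseteq\Sigma^{\rm first}_{\tau+1}\subseteq\Gamma_\tau(\Sigma^{\rm last}_\tau)\subseteq\Gamma_\tau(D'_\tau).
\end{equation}
This is (H2).

\emph{Deleting isolated bursts.} Take a point of $X$ whose cell is more than $100$ cells from $X'$. Within $90$ cells of it, no arrow is enabled, and by \eqref{eq:chain} the calm readings find no defects. All the activity there consists of one burst and its debris. The cells within distance $35$ of a cell of that burst form a closed box, which contains the given point and no cell of $X'$. There are finitely many such boxes, since $F$ is finite. Deleting them gives a reduct $Y$ of $X$ with the following property, for $Y'=X'$:
\begin{quote}
$(*)$ Every point of $Y$ lies within $100$ cells of $Y'$, and $Y$ contains every point of $X$ that lies in a cell of $Y'$.
\end{quote}
This also proves the last claim of the lemma.

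\emph{Lifting closed boxes.} Suppose that $(*)$ holds and that $Z'$ is closed for $Y'$. Let $Z$ be the union of the cells of $Z'$ at depth more than $100$, where depth is the distance to the complement of $Z'$. The shell of $Z$ lies in cells of depth $101$. Each cell of $Y'$ is outside $Z'$ or has depth more than $w\ge500$. Hence $Z$ is closed for $Y$, and $(*)$ holds for $Y\setminus Z$ and $Y'\setminus Z'$. Every reduct $Y'$ of $X'$ is thus matched by a reduct $Y$ of $X$ satisfying $(*)$. Taking $Y'=\emptyset$ shows that the original history is harmless whenever the new one is.

\emph{Lifting stubs.} Suppose that $Z'$ is a stub for a reduct $Y'$, with column $\{u\}\times(\tau_1-w,\tau_1]$. Put $\tau=\tau_1-200$. Deleting a closed box removes only points more than $w$ away from those that remain. So within $102$ cells of $(u,\tau)$, the set $X'$ itself consists of the column alone.

Since $(u,\tau)\notin F'$ and $d_\tau(u)=1$, the first calm reading of period $\tau$ finds $c_u$ occupied, at some time $t$. By Lemma~\ref{lem:burst}, the colonies occupied during that round lie in $\Gamma_{\tau-1}(D'_{\tau-1})$. This set has only one element within distance $100$ of $u$, which must be $u$. Thus $c_u$ is the only occupied site within $100$ colonies during the $w$ waiting steps that end at $t$.

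Remove $100$ layers of cells from the sides and bottom of $Z'$, and cut the resulting box off at time $t$. By $(*)$, its shell meets $Y$ exactly in the fault-free column over $c_u$. It is a stub for $Y$, which is impossible. This proves (H3).
\end{proof}

\subsection{Tolerating linearly many faults}

\begin{lemma}\label{lem:top}
For large $n$, a history of $\mathsf P_n$ with fewer than $m$ faults in every window is harmless. Its activity ends within two epochs of the last fault.
\end{lemma}

\begin{proof}
In the spreading part of each check, choose a run of $n$ fault-free steps. Call the run a \emph{pause} if no site is occupied at its start. A pause contains no activity. At any time, let $J$ be the set of sites that have been occupied, or within distance $1$ of a fault, since the last pause. Let $H$ be the union of $J$ and the flagged sites. Regarding sites at distance $1$ as connected, define
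\begin{align*}
\Psi&=\#\{\text{unflagged sites of }J\}+\#\{\text{components of $H$ that meet }J\},\\
\Phi&=\min\sum_G\big(\mathrm{width}(G)+\mathrm{height}(G)+4w+8\big),
\end{align*}
where the minimum is over covers of $H$ by rectangles $G$. While $\Phi<n/8$, the rectangles of a minimal cover are at least $2w+4$ apart, since two closer ones could be merged at a lower cost.

Every window contains a fault-free epoch. We argue by induction from the end of one such epoch, where $H=\emptyset$, to the end of the next. The number of faults in between is $f<2m$.

\emph{Increases of $\Psi$.} A fault raises $\Psi$ directly by at most $10$. Raising flags cannot increase $\Psi$. Neither can moving a defect, since the defect moves to an adjacent site that is flagged or already in $J$.

It remains to consider the erasure of flags in a check. If the check has no pause, then $b=1$ everywhere after the chosen run. Flags are then erased only at the sites of later faults, which raises $\Psi$ by at most $1$ per fault. If the check has a pause, $\Psi$ drops to zero. For the rest of that check, $J$ consists only of neighbourhoods of new faults, so $\Psi$ is at most $10$ per new fault, whichever flags are erased. In total, $\Psi$ increases by at most $11f$.

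\emph{Growth during a cycle.} Add to $H$ the neighbourhoods of all faults of the cycle, and take a minimal cover. Parts (i)--(iii) keep $H$ inside this cover. Part (iv) can enlarge a rectangle $G$ of the cover at most to $G^{+w}$, which raises $\Phi$ by $4w$. The sets $G^{+w}$ are not adjacent, so $\Psi$ is a sum of contributions from each of them.

Suppose that $G$ contains no fault of this cycle. It can grow only if a defect survives to part (iv) in one of its flagged rectangles $G_0$. We show that such a defect lowers the contribution of $G$ to $\Psi$.

The ring $G_0^{+w}\setminus G_0$ must meet $J$. Otherwise the box with base $G_0^{+w}$, extending from the last pause to the start of part (iv), would be a stub. If some site of $J$ in the ring is unflagged, part (iv) flags it, and $\Psi$ decreases. If all of them are flagged, none is adjacent to $G_0$, because the flagged rectangles are non-adjacent. Then $G_0$ is a component of $H$ that meets $J$. Part (iv) joins it to another such component, and again $\Psi$ decreases.

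There are therefore at most $11f$ enlargements of rectangles without a fault, and at most $f$ others. Each fault also adds at most $4w+14$ to $\Phi$ directly. Hence
\[\Phi\le(4w+14)f+48wf\le53wf<n/8\]
at all times, which justifies the separation used above.

\emph{Conclusion.} The next fault-free epoch starts with $\Psi\le22m$. Each of its cycles in which a defect survives lowers $\Psi$, so no defect is left when its check begins. That check has a pause and erases every flag. Thus $H=\emptyset$, which completes the induction.

Between two successive pauses, all the activity lies over the set $J$ reached just before the second. Enlarge by $w$ the rectangles of a minimal cover at that time, and extend them in time into both pauses. The resulting boxes are closed and contain all of this activity. Finitely many such boxes exhaust $X$.
\end{proof}

\subsection{The threshold theorem}

\begin{theorem}\label{thm}
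For every anyonic system there are positive constants $\eta_c,\alpha,c,C$ with the following property. Let $n$ be a sufficiently large multiple of $6$. There is an $\ell$ such that $L=nQ^\ell\le Cn(\log n)^\alpha$ and the local circuit $\mathcal S^\ell(\mathsf P_n)$ protects the code space of the $L\times L$ torus, as follows.

Start from any code state, possibly entangled with a reference system. Run the circuit for $T\ge1$ steps under any local noise of strength $\eta\le\eta_c$, acting on all of its quantum and classical components. Then run it for $\mathrm{poly}(L)$ steps without noise. The trace distance between the final and initial states of the system and reference is at most
\[C\,T\exp\!\big(-cL/(\log L)^\alpha\big).\]
\end{theorem}

As in \cite{DP}, the final noiseless steps serve only to express that the information is still recoverable at time $T$.

\begin{proof}
A window of $\mathsf P_n$ contains $N=O(n^6)$ space-time points. Take $\eta_c$ from Lemma~\ref{lem:noise}, and let $\ell$ be the least integer with $\theta_\ell\le1/(8N)$. Then $2^\ell=O(\log n)$, so $Q^\ell=O((\log n)^\alpha)$ with $\alpha=\log_2Q$.

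Call $\mathcal F$ \emph{good} if every window contains fewer than $m$ points of $F_\ell$. Take a branch of a good $\mathcal F$. By Lemma~\ref{lem:branch} it is a history of $\mathcal S^\ell(\mathsf P_n)$. Applying Lemma~\ref{lem:sim} $\ell$ times gives a history of $\mathsf P_n$ with fault set $F_\ell$, which is harmless by Lemma~\ref{lem:top}. The branch is therefore harmless. A top-level step lasts $U^\ell=\mathrm{polylog}\,L$ physical steps, so the same lemmas show that its activity ends by time $T+\mathrm{poly}(L)$. By Lemma~\ref{lem:branch}, it acts on the code space as a scalar. Summing over branches and over good $\mathcal F$, we obtain
\[V|\psi\rangle=|\psi\rangle\otimes|\mathrm{env}\rangle+V_{\rm bad}|\psi\rangle,\]
where $|\mathrm{env}\rangle$ does not depend on $\psi$ and $V_{\rm bad}$ is the sum over the other fault sets.

Let $\beta_i$ be the indicator that window $i$ contains at least $m$ points of $F_\ell$. By inclusion--exclusion,
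\[\beta_i=\sum_{j\ge m}(-1)^{j-m}\binom{j-1}{m-1}\sum_{|I|=j}\chi^\ell_I ,\]
where $I$ runs over subsets of the window. If we replace each coefficient by its absolute value and each $\chi^\ell_I$ by $\theta_\ell^{|I|}$, the result is at most $\sum_{j\ge m}(2N\theta_\ell)^j\le2\cdot4^{-m}$. Different windows are disjoint. Lemma~\ref{lem:noise} therefore gives $\|\langle\beta_{i_1}\cdots\beta_{i_s}\rangle\|\le(2\cdot4^{-m})^s$ for distinct indices. Only $O(T)$ windows can meet $F_\ell$, so
\[\|V_{\rm bad}\|=\Big\|\Big\langle1-\prod_i(1-\beta_i)\Big\rangle\Big\|\le(1+2\cdot4^{-m})^{O(T)}-1 .\]
This is $O(T4^{-m})$ when $T4^{-m}\le1$, and the claimed bound is trivial otherwise. The trace distance is $O(\|V_{\rm bad}\|)$, and $m=\Omega(L/(\log L)^\alpha)$.
\end{proof}

\section{Discussion}\label{sec:disc}

Theorem~\ref{thm} shows that a non-abelian memory needs no reliable classical computer, no long-range communication and no restriction on its fusion rules. Storage for time $T$ with error $\epsilon$ requires a side length of only $\log(T/\epsilon)$, up to a power of $\log\log(T/\epsilon)$. Little more can be expected. A two-dimensional commuting projector code has a logical operator supported on a strip of $O(L)$ sites \cite{HP}, so noise of strength $\eta$ can cause an undetectable logical error with probability $\eta^{O(L)}$. Whether a local circuit can remove the remaining polylogarithm is open.

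The result is one of existence. We have not optimized any constant, the value of $\eta_c$ given by the proof is far too small to be practical, and we report no simulations. Like the circuit of \cite{BDL}, ours is synchronous and hard-wired, with gates that depend on position and time. A homogeneous version would have to generate this pattern by itself, presumably by the methods of \cite{Gacs,Dunnweber}.

For chiral models we have verified (A1)--(A3) only in the phenomenological description. A microscopic treatment would presumably need approximate versions of these properties. Finally, we have treated storage only. Lemma~\ref{lem:sim} holds for an arbitrary program, including one that moves defects along prescribed paths, so it may be a useful starting point for fully local computation by braiding.

\begin{thebibliography}{99}
\bibitem{Kitaev} A. Kitaev, Fault-tolerant quantum computation by anyons, Ann. Phys. 303, 2 (2003).
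\bibitem{Dennis} E. Dennis, A. Kitaev, A. Landahl and J. Preskill, Topological quantum memory, J. Math. Phys. 43, 4452 (2002).
\bibitem{DP} G. Dauphinais and D. Poulin, Fault-tolerant quantum error correction for non-Abelian anyons, Commun. Math. Phys. 355, 519 (2017), arXiv:1607.02159.
\bibitem{Gacs} P. G\'acs, Reliable computation with cellular automata, J. Comput. Syst. Sci. 32, 15 (1986).
\bibitem{Harrington} J. Harrington, Analysis of quantum error-correcting codes: symplectic lattice codes and toric codes, PhD thesis, Caltech (2004).
\bibitem{Schotte} A. Schotte, L. Burgelman and G. Zhu, Fault-tolerant error correction for a universal non-Abelian topological quantum computer at finite temperature, arXiv:2301.00054.
\bibitem{Davydova} M. Davydova et al., Universal fault tolerant quantum computation in 2D without getting tied in knots, arXiv:2503.15751.
\bibitem{Lyons} A. Lyons and B. J. Brown, Quantum computing with anyons is fault tolerant, arXiv:2602.11258.
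\bibitem{Ren} Y. Ren, M. Davydova, S. Balasubramanian and A. Bauer, Provable circuit-level thresholds for non-abelian topological phases, arXiv:2611.08488.
\bibitem{BDL} S. Balasubramanian, M. Davydova and E. Lake, A local automaton for the 2D toric code, arXiv:2412.19803.
\bibitem{Tsirelson} B. S. Tsirelson, Reliable storage of information in a system of unreliable components with local interactions, Lecture Notes in Math. 653, 15 (1978).
\bibitem{Selub} N. Selub, A. Bhardwaj and E. Lake, Local decoders for fault-tolerant quantum computation and translation-invariant stabilizer codes, arXiv:2609.11457.
\bibitem{Dunnweber} G. D\"unnweber, G. Styliaris and R. Trivedi, Quantum memory and autonomous computation in two dimensions, arXiv:2601.20818.
\bibitem{Drechsler} N. Drechsler, Y. Oreg and D. Aharonov, Autonomous quantum memories from classical stochastic processes, arXiv:2610.05589.
\bibitem{Chirame} S. Chirame, A. Prem, S. Gopalakrishnan and F. J. Burnell, Stabilizing non-Abelian topological order against heralded noise via local Lindbladian dynamics, arXiv:2410.21402.
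\bibitem{BH} S. Bravyi and J. Haah, Quantum self-correction in the 3D cubic code model, Phys. Rev. Lett. 111, 200501 (2013).
\bibitem{WH} J. R. Wootton and A. Hutter, Active error correction for Abelian and non-Abelian anyons, Phys. Rev. A 93, 022318 (2016).
\bibitem{DN} N. Delfosse and N. H. Nickerson, Almost-linear time decoding algorithm for topological codes, Quantum 5, 595 (2021).
\bibitem{AGP} P. Aliferis, D. Gottesman and J. Preskill, Quantum accuracy threshold for concatenated distance-3 codes, Quantum Inf. Comput. 6, 97 (2006).
\bibitem{HP} J. Haah and J. Preskill, Logical operator tradeoff for local quantum codes, Phys. Rev. A 86, 032308 (2012).
\bibitem{LW} M. Levin and X.-G. Wen, String-net condensation: a physical mechanism for topological phases, Phys. Rev. B 71, 045110 (2005).
\bibitem{JNPW} C. Jones, P. Naaijkens, D. Penneys and D. Wallick, Local topological order and boundary algebras, arXiv:2307.12552.
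\bibitem{QW} Y. Qiu and Z. Wang, Ground subspaces of topological phases of matter as error correcting codes, Ann. Phys. 422, 168318 (2020).
\bibitem{LW2} M. Levin and X.-G. Wen, Detecting topological order in a ground state wave function, Phys. Rev. Lett. 96, 110405 (2006).
\bibitem{SKK} B. Shi, K. Kato and I. H. Kim, Fusion rules from entanglement, Ann. Phys. 418, 168164 (2020).
\bibitem{HJPW} P. Hayden, R. Jozsa, D. Petz and A. Winter, Structure of states which satisfy strong subadditivity of quantum entropy with equality, Commun. Math. Phys. 246, 359 (2004).
\bibitem{KL} E. Knill and R. Laflamme, Theory of quantum error-correcting codes, Phys. Rev. A 55, 900 (1997).
\end{thebibliography}

\appendix
\section{Levin--Wen models are anyonic}

We use the square-lattice form of the model \cite{LW} given in \cite{JNPW}. Let the simple objects of the category have dimensions $d_i$, and put $\mathcal D^2=\sum_id_i^2$. Each vertex carries the space $\bigoplus\Hom(i\otimes j,k\otimes l)$, with one simple label on each of its four legs. An edge projector requires the two labels of an edge to agree. A plaquette projector equals $\mathcal D^{-2}\sum_sd_sO_s$ where its four edge projectors hold, and vanishes elsewhere. Here $O_s$ inserts a loop labelled $s$ and fuses it into the four edges. All these projectors commute. Let $P_\Lambda$ be the product of those whose vertices all lie in $\Lambda$.

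We use the following result \cite[Theorem 4.8]{JNPW}; see also \cite{QW}. If $\Lambda$ is a rectangle and $E$ is supported on a rectangle that avoids the boundary of $\Lambda$, then
\begin{equation}\label{eq:lto}
P_\Lambda EP_\Lambda\in\mathbb CP_\Lambda .
\end{equation}

Take $2L\times2L$ vertices, and let site $x$ own the vertices $2x+\{0,1\}^2$. Put $V_x=2x+\{-1,0,1\}^2$ and $\Pi_x=P_{V_x}$. An edge or plaquette contained in a union of sets $V_x$ is contained in one of them. Hence $\prod_x\Pi_x=P_{\bigcup_xV_x}$ for any set of sites, and (A1) follows from \eqref{eq:lto}.

\subsection*{Adding one vertex}

Let $z\notin\Lambda$ have $f\ge1$ nearest neighbours outside $\Lambda$, and call the corresponding legs of $z$ \emph{free}. Write $P_{\Lambda\cup z}=P_\Lambda P_z$, where $P_z$ is the product of the projectors that involve $z$. It contains $p\le2$ plaquettes. Let $P_0\ge P_\Lambda$ be the product of the edge projectors of these plaquettes that do not involve $z$. Let $\omega$ be the product of the dimensions of the labels on the free legs, and $\omega'$ the same product over the legs of $\Lambda$ that point to $z$.

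\begin{lemma}\label{lem:trace}
$\Tr_z(\omega P_z)=\kappa\,\omega'P_0$, where $\kappa=\mathcal D^{2(f-1-p)}$.
\end{lemma}

\begin{proof}
Expand the plaquettes in loops. The trace forces the labels on the non-free legs to be unchanged, so we fix them. Consider first the term in which all loops are trivial. Summing the dimension of the vertex space over the free labels, with weight $\omega$, gives $\mathcal D^{2(f-1)}\omega'$, because $d_id_j=\sum_kN_{ij}^kd_k$. With the prefactor $\mathcal D^{-2p}$, this term is the right-hand side.

If there are other terms, then $p\ge1$ and the non-free legs are consecutive. Let $y$ be the tensor product of their labels. View a state at $z$ as a morphism $\phi$ from the product of the free labels to $y$. Summing over the free labels and over orthogonal bases gives the completeness relation
\[\sum\omega\,\frac{\phi\phi^\dagger}{\operatorname{tr}(\phi^\dagger\phi)}=\mathcal D^{2(f-1)}\,\mathrm{id}_y .\]
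Each term of the loop expansion acts at $z$ by composing $\phi$ with an endomorphism of $y$, with a coefficient independent of the free labels. Its weighted trace over $z$ is therefore proportional to the categorical trace of that endomorphism. In the endomorphism, each loop label $s$ appears as a line ending on an outermost strand of $y$, and this is the only vertex on that strand. Closing the strand produces a morphism from $1$ to $s$, which vanishes unless $s=1$.
\end{proof}

Let $|i\rangle,|j\rangle$ run over an orthonormal basis at $z$. By Lemma~\ref{lem:trace}, the operators
\[\kappa^{-1/2}\,P_z\,\omega^{1/2}|i\rangle\langle j|\,\omega'^{-1/2},\]
together with $1-P_0$, are the Kraus operators of a channel. They commute with $P_\Lambda$. So this \emph{extension channel} maps the range of $P_\Lambda$ into that of $P_{\Lambda\cup z}$. It acts within distance $1$ of $z$ and depends only on the part of $\Lambda$ found there.

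\subsection*{Mobility}

To apply $\mathcal M_{uv}$, measure $\Pi_u$ and stop if $u$ is empty. Otherwise measure the projectors of the eight surrounding sites. By linearity we may suppose that every $\Pi_y$ has a definite value. Let $\Lambda$ be the union of the $V_y$ over the empty sites $y\ne v$, so that the state lies in the range of $P_\Lambda$.

Use extension channels to add the missing vertices of $V_u$ in the following order: the corners, the three midpoints of sides not facing $v$, the centre, and the last midpoint. Each has a free leg when it is added. A missing corner is adjacent to a missing midpoint. The three midpoints are adjacent to the centre, the centre to the last midpoint, and the last midpoint to $2v$. These channels depend only on the measured outcomes. Afterwards $u$ is empty, and so is every site other than $v$ that was empty before. This proves (A2).

\subsection*{Annihilation}

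We first derive the area law of \cite{LW2} in the form that we need. Let $\Omega_\Lambda$ be the product of the dimensions of the labels on the set $\partial\Lambda$ of legs leaving $\Lambda$. Lemma~\ref{lem:trace} says that $\Tr_z(\Omega_{\Lambda\cup z}P_{\Lambda\cup z})=\kappa\,\Omega_\Lambda P_\Lambda$.

Suppose that a state satisfies all projectors in a rectangle $\Lambda'$. Let $\Lambda$ be a connected region without holes in the interior of $\Lambda'$. By \eqref{eq:lto}, the state has the same marginal on $\Lambda$ as the normalized operator $\Omega_{\Lambda'}P_{\Lambda'}$. Tracing out vertices from the outside in shows that this marginal is proportional to $\Omega_\Lambda P_\Lambda$. Tracing out the remaining vertices and using Euler's formula gives $\Tr(\Omega_\Lambda P_\Lambda)=\mathcal D^{2(|\partial\Lambda|-1)}$. The entropy is therefore
\begin{equation}\label{eq:area}
S(\Lambda)=\sum_{e\in\partial\Lambda}\big(\log\mathcal D^2-\langle\log d_e\rangle\big)-\log\mathcal D^2,
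\end{equation}
where the brackets now denote an expectation value.

Let $\psi$ be a unit vector with $\Pi_B\psi=\psi$, and let $\xi\propto\Pi_{B\setminus u}E\psi$ be a unit vector, with $u$ and $E$ as in (A3). We show that $\xi$ can be created from $\psi$ near $u$, following the isomorphism argument of Shi, Kato and Kim \cite{SKK}.

Projectors that do not overlap $E$ act trivially. So $\xi=E'\psi$, with $E'$ supported within a bounded distance of $B^{-r}$. By \eqref{eq:lto} applied to $E'^\dagger E'$, the states $\xi$ and $\psi$ have the same marginal outside a slightly larger rectangle $G$ of vertices, which contains $2u$. If $r$ is a large enough constant, $G$ lies well inside $B$.

Suppose that the top row of $G$ is more than four rows above $2u$. Define four regions:
\begin{itemize}[nosep]
\item region $2$ is the top row of $G$, and region $3$ is the row of $G$ below it;
\item region $1$ is the row above $G$, prolonged by one vertex at each end, together with the two vertices flanking region $2$;
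\item region $0$ is the rest of the exterior of $G$.
\end{itemize}
Both states satisfy all projectors in a rectangle surrounding regions $1$, $2$ and $3$, so their marginals agree there. Every edge leaving region $2$ enters region $1$ or $3$. Equation \eqref{eq:area} therefore gives $S(12)+S(23)-S(1)-S(3)=0$. By strong subadditivity, this quantity bounds the conditional mutual information $I(0:2|1)$, which thus vanishes in both states. A state with $I(0:2|1)=0$ is determined by its marginals on $01$ and $12$ \cite{HJPW}. Hence $\xi$ and $\psi$ agree on $012$, and we may remove the top row from $G$.

Repeating this on all four sides shrinks $G$ into the sites $u^{+2}$. Two pure states with equal marginals outside $G$ differ by a unitary on $G$. So $\xi\in\mathcal E\psi$, where $\mathcal E$ is the space of operators $\Pi_{u^{+3}\setminus u}E_0$ with $E_0$ supported in $u^{+2}$.

It remains to apply the recovery of Knill and Laflamme \cite{KL}. Put $\tilde\Pi=\Pi_{u^{+5}}$. By \eqref{eq:lto}, we can choose $E_j\in\mathcal E$ such that $\tilde\Pi E_i^\dagger E_j\tilde\Pi=\delta_{ij}\tilde\Pi$ and the $E_j\tilde\Pi$ span $\mathcal E\tilde\Pi$. Then $\Theta=\sum_jE_j\tilde\Pi E_j^\dagger$ is a projector. It commutes with every $\Pi_y$ with $y\ne u$, and it fixes both $\xi$ and $\psi$. Let $\mathcal A_u$ have the Kraus operators
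\[\Pi_u,\qquad\tilde\Pi E_j^\dagger(1-\Pi_u),\qquad(1-\Theta)(1-\Pi_u).\]
None of them creates a defect at an empty site. Those of the second kind leave $u$ empty. The last one annihilates $\xi$, because $\Pi_u\xi$ is a multiple of $\psi$ by (A1). This proves (A3) and completes the proof of Proposition~\ref{prop}.

\end{document}
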